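\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Y}{\mathfrak{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Special Lagrangians and infinite distance]{Special Lagrangian submanifolds and infinite Weil--Petersson distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
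\begin{abstract}
We prove that a polarized degeneration of Calabi--Yau threefolds is at infinite Weil--Petersson distance if and only if the Ricci-flat fibers are covered, up to a set of vanishing measure, by compact embedded special Lagrangians whose volumes tend to zero. We find their topology and their volumes, which decay exponentially in the distance. This produces the towers of special Lagrangian cycles predicted by Grimm--Palti--Valenzuela, in one-parameter limits of every type. The construction works in any dimension $n$ when the essential skeleton has positive dimension at least $n-2$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\pi:\X\to\Delta$ be a projective family over the disc whose fibers $X_t$, $t\neq0$, are connected $n$-dimensional manifolds with trivial canonical bundle, and let $L$ be a relatively ample line bundle over $\Delta^\times$. We take both to be restrictions of algebraic data over a curve. Write $\omega_t$ for the Ricci-flat K\"ahler metric in $c_1(L|_{X_t})$, $\mu_t$ for its volume measure normalized to have mass one, and $T=-\log|t|^2$.

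A real $n$-dimensional submanifold of $X_t$ is special Lagrangian if $\omega_t$ and the imaginary part of some holomorphic volume form both restrict to zero on it. A compact one minimizes volume in its homology class.

A finite base change will not affect our statements, so we assume that $\X$ is smooth and $X_0=\sum_iE_i$ is reduced with simple normal crossings. Let $\Omega$ be a section of $K_{\X/\Delta}$ with divisor $\sum_ia_iE_i$, where $\min a_i=0$. Let $m+1$ be the largest number of components with $a_i=0$ that have a common point, so that $m$ is the dimension of the essential skeleton. We call a connected component $E$ of such an intersection a \emph{deepest stratum}. It has dimension $d=n-m$, and the residue of $\Omega$ is a nonzero holomorphic $d$-form $\Omega_E$ on it. Up to birational equivalence, $(E,\pm\Omega_E)$ is independent of choices \cite[Chapter 4]{Ko}. By \cite{BJ},
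\begin{equation}\label{mass}
\Big|\int_{X_t}\Omega_t\wedge\overline{\Omega_t}\Big|=(c_0+o(1))T^m,\qquad c_0>0.
\end{equation}

The origin is at finite Weil--Petersson distance exactly when $m=0$ \cite{Wa}. Tosatti \cite{To} showed that one can then fill in the family with a Calabi--Yau variety with canonical singularities, and by \cite{RZ,Ta,To} this is also the case in which the metrics do not collapse. For threefolds, the infinite distance cases $m=1,2,3$ are called types II, III and IV.

What should appear at infinite distance is predicted by the distance conjecture of Ooguri--Vafa \cite{OV}. In the form given to it by Grimm--Palti--Valenzuela \cite{GPV}, it asks for a tower of special Lagrangian cycles whose volumes decay exponentially in the distance. For $m=n$ these should be the tori of Strominger--Yau--Zaslow \cite{SYZ}, which were constructed on the generic region by Y. Li \cite{Li2,Li3}, using a theorem of Blum--Liu \cite{BL}. In types II and III, cycles fibered in circles over a surface, or in $2$-tori over a circle, were proposed on physical and Hodge-theoretic grounds in \cite{HMWW,MWW}. We prove that such special Lagrangians always exist, and that they characterize infinite distance.

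\begin{theorem}\label{main}
For a family of Calabi--Yau threefolds as above, the following are equivalent:
\begin{itemize}
\item[(a)] The origin is at infinite Weil--Petersson distance.
\item[(b)] There are $C>0$ and sets $U_t\subset X_t$ with $\mu_t(U_t)\to1$, such that every point of $U_t$ lies on a compact embedded special Lagrangian of volume at most $CT^{-1/2}$.
\item[(c)] There are $t_i\to0$, $\ve_i\to0$ and subsets of $X_{t_i}$ with measure bounded away from zero, each of whose points lies on a compact special Lagrangian of volume at most $\ve_i$.
\end{itemize}
\end{theorem}

The measure condition in (c) cannot be dropped, because nodal degenerations have small special Lagrangian spheres \cite{HS}.

Theorem \ref{main} follows from a more precise result. Let $\Lambda=H_d(E,\Z)$ if $d\leq1$, and let $\Lambda$ be the transcendental lattice of $E$ if $d=2$. For $d\leq1$ let $\mathcal{C}\subset\Lambda$ be the set of primitive classes. For $d=2$ we construct in Lemma \ref{k3} a set $\mathcal{C}\subset\Lambda$ of classes of positive square. It is closed under multiplication by positive integers, and the arguments of the periods $\int_\gamma\Omega_E$, $\gamma\in\mathcal C$, are dense in the circle.

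\begin{theorem}\label{tower}
Let $n$ be arbitrary, and suppose that $m\geq1$ and $d\leq2$. There is $c>0$ with the following property. For each $\gamma\in\mathcal{C}$ there are sets $U_t\subset X_t$ with $\mu_t(U_t)\to1$, such that every point of $U_t$ lies on a compact embedded special Lagrangian $M\subset (X_t,\omega_t)$ with
\begin{equation}\label{volume}
\vol(M)=(c+o(1))\Big|\int_\gamma\Omega_E\Big|\,T^{-m/2}.
\end{equation}
If $d\leq1$, then $M$ is a fiber of a special Lagrangian torus fibration of an open subset of $X_t$. If $d=2$, then $M$ is diffeomorphic to $(S^1)^m\times\Sigma$, where $\Sigma$ is a surface of genus $1+\gamma^2/2$.

The rate is optimal: for every $\ve>0$ there is $c_\ve>0$ such that, for small $t$, the compact special Lagrangians of volume less than $c_\ve T^{-m/2}$ all lie in a set of measure at most $\ve$.
\end{theorem}

By the asymptotics in \cite{Wa}, the Weil--Petersson distance from a fixed fiber to $X_t$ is $D=(\sqrt{m/2}+o(1))\log T$. Hence the volumes \eqref{volume} are $\exp(-(\sqrt{m/2}+o(1))D)$. For $d=1,2$ we obtain infinitely many homology classes, although how small $t$ must be depends on $\gamma$. On a fixed fiber, the multiples of one class are represented by unions of members of its family. We treat only one-parameter families, and we do not compute the counting invariants discussed in \cite{HMWW}.

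The case $d=0$ is due to Li and Blum--Liu, and our proof of it does not use their canonical bases. For $0<m<n$, the metrics on the generic region were described for certain hypersurface degenerations by Sun--Zhang \cite{SZ} and Li--Tosatti \cite{LT}. We need such a description for an arbitrary family. Moreover, our special Lagrangians do not shrink in the directions of $E$. When $d=2$ they cannot in general be moved off a divisor of $E$, so we need smooth convergence outside a \emph{finite} subset of a suitable model of $E$. Section 2 obtains this from an energy estimate, the Minimal Model Program and the Schwarz lemma. Section 3 constructs the special Lagrangians.

\section{The Ricci-flat metric near a typical point}
We assume $m\geq1$ and $d\leq2$. The parameter $t$ runs through a sequence tending to $0$, which we replace by subsequences when needed. Constants are independent of $t$, and $\asymp$ denotes uniform equivalence. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$.

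Replacing $L$ by a power, we may choose $\X$ so that $L$ extends to a Hermitian line bundle $\LL$ whose curvature $\theta$ is K\"ahler. Write $\omega_t=\theta+dd^c\vp_t$. By the uniform Skoda and $L^\infty$ estimates of \cite{Li1}, we can normalize so that
\begin{equation}\label{linf}
|\vp_t|\leq CT.
\end{equation}
Let $x_i=-\log|\tau_i|^2$, where $\tau_i$ is the section defining $E_i$, measured with a smooth metric. On $X_t$ we have $-C\leq x_i\leq T+C$, and $dd^cx_i$ is the restriction of a fixed smooth form.

Fix a deepest stratum $E\subset E_0\cap\dots\cap E_m$. Put $x=(x_1,\dots,x_m)$ and $\sigma=\{\xi\in\R^m:\xi_j>0,\ \sum\xi_j<1\}$. For a small fixed $\delta>0$,
\begin{equation}\label{ref}
\omega^0=\theta+\delta T^{-1}dd^c|x|^2\asymp\theta+T^{-1}\sum_{j=1}^mdx_j\wedge d^cx_j
\end{equation}
is a K\"ahler form on $X_t$ cohomologous to $\omega_t$.

A \emph{chart} is a polydisc centered on $E$, with coordinates $(z_0,\dots,z_m,s)$, $s\in U\subset\C^d$, such that $t=z_0\cdots z_m$ and $\Omega\neq0$ near its closure. On $X_t$ we use the coordinates $(z_1,\dots,z_m,s)$, and we put $\xi_j=-T^{-1}\log|z_j|^2=x_j/T+O(1/T)$. When $\xi$ lies in a compact subset of $\sigma$,
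$$\omega^0\asymp T|d\xi|^2+T^{-1}|d\arg z|^2+|ds|^2,\qquad \mu_t\asymp(\omega^0)^n\asymp\lambda,$$
where $\lambda$ is Lebesgue measure in $(\xi,\arg z,s)$. By \cite{BJ}, finitely many such regions, attached to the various deepest strata, carry all but an arbitrarily small part of $\mu_t$ as $t\to0$.

Let $u_t$ be $\theta$-psh functions on $X_t$ with $|u_t|\leq CT$. Integration by parts gives $\int du_t\wedge d^cu_t\wedge(\omega^0)^{n-1}\leq CT$. So in a chart the $\xi$-derivatives of $u_t/T$ are bounded in $L^2_{\rm loc}(\lambda)$, and the other derivatives tend to zero. A subsequence of $u_t/T$ therefore converges in $L^2_{\rm loc}$ to a function of $\xi\in\sigma$, which we call its \emph{profile}. It is convex, because torus averages of psh functions are convex. It is independent of the chart, because $E$ is irreducible. We fix a subsequence along which $\vp_t$ has a profile $f$.

Call $\xi\in\sigma$ \emph{generic} if $1,\xi_1,\dots,\xi_m$ are linearly independent over $\Q$. Give $z_j$ the weight $\xi_j$, where $\xi_0=1-\sum_{j\geq1}\xi_j$. A nonzero algebraic section of $\LL^k$ then has a unique term $z^\alpha g(s)$ of least weight in its Taylor series. We call $k^{-1}(\alpha_0-\alpha_j)_{j=1}^m$ its \emph{slope}, and we let $P(\xi)\subset\R^m$ be the convex hull of all slopes, for all $k\geq1$.

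\begin{lemma}\label{slope}
If a profile $\tilde f$ is differentiable at a generic point $\xi$, then $\nabla\tilde f(\xi)\in\overline{P(\xi)}$.
\end{lemma}
\begin{proof}
This is a form of Demailly's approximation argument. Choose a chart in which $(z_1,\dots,z_m,s)=(h_1/h_0,\dots,h_n/h_0)$, for sections $h_i$ of some $\LL^{k_1}$ with $h_0\neq0$ on the chart. Let $\tilde f$ be the profile of $u_t$. Choose points $q_t$, with $s$ in a compact subset of $U$, such that $\xi(q_t)\to\xi$ and $u_t(q_t)/T\to\tilde f(\xi)$.

Put $k_0=nk_1+1$. For every $k$ there are $e_t\in H^0(X_t,L^{k+k_0})$ with
\begin{equation}\label{ot}
|e_t(q_t)|^2=e^{ku_t(q_t)},\qquad\int_{X_t}|e_t|^2e^{-ku_t}d\mu_t\leq e^{CT},
\end{equation}
where $C$ is independent of $k$. Indeed, apply the Ohsawa--Takegoshi theorem on the coordinate ball of radius $e^{-T}$ about $q_t$, and cut off. Then correct by H\"ormander's theorem with the weight $ku_t+n\log\sum_i|h_i-c_ih_0|^2$, where $c_i$ are the coordinates of $q_t$. The curvature is at least $\theta$, the bundle $K_{X_t}$ is trivial, and each step loses a factor at most $e^{CT}$.

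Let $c_t(\xi')$ be $T^{-1}$ times the logarithm of the mean of $|e_t|^2$, in a local trivialization, over the part of the chart above $\xi'$. This is a convex function. By Hartogs' lemma in the coordinates $(T^{-1}\log z,s)$, we have $u_t/T\leq\tilde f+o(1)$ locally uniformly. So \eqref{ot} and the submean inequality show that a subsequence of $c_t$ converges to a convex function $c$, with $c\leq k\tilde f+C$ on $\sigma$ and $c(\xi)\geq k\tilde f(\xi)$.

The weights $\xi$ define a non-Archimedean norm on the sections of $L^{k+k_0}$ over the discretely valued field $\C((t))$. This norm has an orthogonal basis, which by approximation can be taken algebraic. Orthogonality says that the leading terms of the basis are linearly independent over $\C$, after substituting $z_0=t/(z_1\cdots z_m)$ and dropping powers of $t$. Near $\xi$ the other terms are exponentially smaller. Expanding $e_t$ in this basis, we see that near $\xi$ the function $c$ is a maximum of affine functions with gradients in $(k+k_0)P(\xi)$. One of them supports $c$ at $\xi$. Hence there is $p_k\in P(\xi)$ with
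$$\tilde f(\xi)+\frac{k+k_0}{k}\,p_k\cdot(\xi'-\xi)\leq\tilde f(\xi')+\frac Ck\qquad(\xi'\in\sigma),$$
and so $p_k\to\nabla\tilde f(\xi)$.
\end{proof}

The next lemma is the key point. Its energy estimate is a quantitative version of the differentiability argument of Berman--Boucksom \cite{BB}.

\begin{lemma}\label{interior}
For almost every $\xi\in\sigma$, the vector $\nabla f(\xi)$ lies in the interior of $P(\xi)$, and on no rational affine hyperplane.
\end{lemma}
\begin{proof}
We work in one chart, over a ball relatively compact in $\sigma$. A smooth vector field $v=\sum v_j(\xi)\partial_{\xi_j}$ supported in this ball is also a vector field on the chart. Write $\omega_t$ in terms of a local potential. The angular derivatives integrate to zero, so
\begin{equation}\label{hess}
T^{-1}\int|v|^2_{\omega_t}d\lambda\longrightarrow C\int D^2f(v,v),
\end{equation}
where $D^2f$ is the Hessian measure.

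Since $\int\tr_{\omega_t}\omega^0\,d\mu_t=n$, the pushforwards of $T|\nabla\xi|_{\omega_t}^2\lambda$ subconverge to a finite measure $\nu$. For a unit vector $e$ and a test function $\zeta$, Cauchy--Schwarz and \eqref{hess} give
$$\Big(\int\zeta^2d\xi\Big)^2\leq C\int\zeta^2d\nu\int\zeta^2D^2f(e,e).$$
By differentiation of measures, the Alexandrov Hessian of $f$ is positive definite almost everywhere. Each level set of $e\cdot\nabla f$ is therefore null, which proves the second assertion.

Now let $\chi\in C^\infty_c(\sigma)$ and $\chi_t=T\chi(x/T)$. By \eqref{ref} we have $d\chi_t\wedge d^c\chi_t\leq CT\omega^0$ on all of $X_t$. For $0<\ve<1$, let $g$ be the largest $\omega_t$-psh function below $\ve\chi_t$. Put $\omega_g=\omega_t+dd^cg$ and
$$\Theta=\sum_{k=0}^{n-1}\omega_t^k\wedge\omega_g^{n-1-k},\qquad I=\int dg\wedge d^cg\wedge\Theta=\int g(\omega_t^n-\omega_g^n).$$
We have $|g|\leq C\ve T$, and $\omega_g^n$ is carried by $\{g=\ve\chi_t\}$. Since $\int\omega^0\wedge\Theta$ is a fixed intersection number,
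$$I+\int(\ve\chi_t-g)\omega_t^n=\ve\int\chi_t(\omega_t^n-\omega_g^n)=\ve\int d\chi_t\wedge d^cg\wedge\Theta\leq C\ve\sqrt{TI}.$$
Both terms on the left are nonnegative, so both are at most $C\ve^2T$.

Write a profile of $\vp_t+g$ as $f+\ve h_\ve$. The two bounds and \eqref{hess} give
$$\|h_\ve-\chi\|_{L^1}\leq C\ve,\qquad\Big|\int v\cdot\nabla h_\ve\,d\xi\Big|^2\leq C\int D^2f(v,v).$$
So the functionals $v\mapsto\int v\cdot\nabla h_\ve\,d\xi$ are uniformly bounded on $L^2(d\xi+\Delta f)$. As $\ve\to0$ they converge to $\int v\cdot\nabla\chi\,d\xi$ for smooth $v$, hence for all bounded Borel $v$. That is, $\nabla h_\ve\to\nabla\chi$ weakly in $L^1$, and by Mazur's lemma suitable convex combinations converge almost everywhere.

By Lemma \ref{slope}, for almost every $\xi$ the vector $\nabla h_\ve(\xi)$ lies in the closed convex cone generated by $P(\xi)-\nabla f(\xi)$. The same is then true of $\nabla\chi(\xi)$. Taking $\chi=\pm\xi_j$ on our ball, we see that this cone is almost everywhere $\R^m$. This proves the first assertion.
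\end{proof}

\begin{lemma}\label{model}
Let $\xi^0$ be a generic point satisfying Lemma \ref{interior}. After a base change and a toroidal subdivision, there is a normal projective model $\Y$, isomorphic to $\X$ over $\Delta^\times$ and at the generic point of $E$, with the following properties.
\begin{itemize}
\item[(i)] All components of $Y_0$ are $\Q$-Cartier.
\item[(ii)] For some real $b$ with $b_j-b_0=\partial_jf(\xi^0)$, $1\leq j\leq m$, the transform of $\LL_b=\LL+\sum_ib_iE_i$ is ample on $\Y$.
\item[(iii)] The transform $S$ of $E$ is a connected component of $E_0\cap\dots\cap E_m$ in $\Y$, and meets no other component of $Y_0$. It has canonical singularities, and $\Omega_E$ trivializes $K_S$.
\item[(iv)] The pair $(\Y,Y_0)$ is snc along an open set $S^\circ\subset S$ whose complement is finite, and is empty if $d\leq1$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose finitely many sections whose slopes at $\xi^0$ contain $p=\nabla f(\xi^0)$ in the interior of their convex hull. Their leading terms are unchanged for weights near $\xi^0$. Make a base change of large degree, followed by the standard semistable subdivision \cite{KKMS}. Replace $\sigma$ by the small simplex containing $\xi^0$, and $E$ by the corresponding stratum, which is isomorphic to it. Slopes change by a rational affine isomorphism. Each of our sections is now a monomial times a unit at the generic point of $E$.

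Let $B$ be the set of $b$ for which $\LL_b$ is $\R$-linearly equivalent to an ample divisor plus an effective divisor not containing $E$. It is open, convex and nonempty. If one of our sections of $\LL^k$ vanishes to order $\alpha_i$ on $E_i$, then $-\alpha/k\in\overline B$. So the image of $B$ under $b\mapsto(b_j-b_0)_j$ contains $p$.

By \cite{Fu}, $\X$ has a $\Q$-factorial terminal minimal model with trivial canonical bundle, which is dlt with its central fiber as boundary. The map to it is an isomorphism at the generic point of $E$, since $E$ is not contained in the divisor of $\Omega$. On this model every $\LL_b$ is relatively big. By \cite[Corollary 1.1.5]{BCHM}, $B$ has a locally finite rational polyhedral decomposition such that the ample model of $\LL_b$ is constant on each open chamber.

Since $p$ lies on no rational hyperplane, some $b$ above $p$ lies in a chamber of full dimension. Let $\Y$ be its ample model. All nearby $\LL_{b'}$ are ample on $\Y$, which gives (i) and (ii). The map to $\Y$ is an isomorphism at the generic point of $E$, because $E$ is not in the augmented base locus. Also $K_\Y\sim0$, the variety $\Y$ is canonical, and $(\Y,Y_0)$ is log canonical.

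We use the theory of lc centers \cite[Chapters 4 and 7]{Ko}. Because $\Omega_E$ is holomorphic, the different on the stratum over $S$ in a dlt modification is zero. Hence $S$ is a minimal lc center. It is therefore normal, and every lc center meeting it contains it. This gives the first sentence of (iii).

Near a point of $S$, take a Galois cover, \'etale in codimension one, on which $E_0,\dots,E_m$ are Cartier. Their scheme-theoretic intersection $\tilde S$ is Cohen--Macaulay, since the cover is klt. It is generically reduced and is a union of minimal lc centers, so it is normal. Consider a smooth point of $\tilde S$ lying over a smooth point of $S$. The cover is snc there, so the pullback of $\Omega_E$, being a residue, does not vanish. Thus $\tilde S\to S$ is \'etale at this point, and its stabilizer acts trivially on the germ of $\tilde S$. But the Galois group acts freely over the generic point of $S$, where $\Y$ is smooth. So the stabilizer is trivial, which proves (iv). Finally, $\Omega_E$ has no zeros on $S^\circ$ and is holomorphic on a resolution of $S$, which completes (iii).
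\end{proof}

From now on we work on $\Y$. We let $\theta$ be a positive combination of Fubini--Study forms representing $\LL_b$, and define $x$, $\omega^0$ and $\vp_t$ using $\Y$. Then \eqref{linf} and \eqref{ref} still hold, since any two model metrics differ by $O(T)$. By (ii), the new profile has $\nabla f(\xi^0)=0$. Charts are now centered on $S^\circ$.

For a ball $V\Subset\sigma$, let $N_t(V)$ be the set of points of $X_t$, in a small fixed neighborhood of $S$, where $x/T\in V$. It shrinks to $S$ as $t\to0$. All but an arbitrarily small part of its measure lies in finitely many charts. This follows from \cite{BJ} applied to a log resolution of $\Y$, since $S$ contains no smaller lc center.

\begin{proposition}\label{product}
There is a ball $V_0$ about $\xi^0$ with the following property. For each $\ve>0$ there are sets $G_t\subset N_t(V_0)$, with $\mu_t(N_t(V_0)\setminus G_t)\leq\ve$ for small $t$, such that every sequence $q_t\in G_t$ has a subsequence along which $q_t\to s_\infty\in S^\circ$ and
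$$\omega_t\longrightarrow\omega_S+dd^cQ(\Re w),\qquad w_j=\frac{-2\log z_j-x_j(q_t)}{\sqrt T}.$$
The convergence is smooth on compact subsets of $U\times\C^m$, in every chart. Here $Q$ is a positive definite quadratic form, and $\omega_S$ is the Ricci-flat orbifold metric in an ample real class on $S$.
\end{proposition}
\begin{proof}
\emph{Step 1: a convex approximation of $\vp_t$.} We use fiberwise maxima, as in \cite{LT}. Remove from $S$ small balls about the points of $S\setminus S^\circ$, and cover the rest by finitely many charts. In each of them add a local potential of $\theta$ to $\vp_t$, and take the supremum over $s$ and $\arg z$. This gives a convex function of $(-\log|z_j|^2)_j$. Let $F$ be the maximum of these functions. By \eqref{linf} it is uniformly Lipschitz on $TV$, for each $V\Subset\sigma$. We claim that
\begin{equation}\label{upper}
\vp_t\leq F(x)+C\quad\text{on }N_t(V).
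\end{equation}
This is clear in the chosen charts. Near a point of $S\setminus S^\circ$, take local equations of Cartier multiples of $E_1,\dots,E_m$. Their common level sets in $X_t$ have dimension at least $2$, and $x$ varies by $O(1)$ on each. They meet a small ambient sphere inside the chosen charts. The maximum principle on these level sets gives \eqref{upper}.

Consider a region $\{|x-x'|\leq C\}$, with $x'\in TV$. On it $\vp_t-F(x')$ is bounded above, and is at least $-C$ at some point of one of the chosen charts. By compactness of psh functions, applied along a chain of charts, it is bounded in $L^1$ in every fixed chart, using the coordinates $(\log z,s)$. Summing over such regions,
\begin{equation}\label{lone}
\int_{N'}|F(x)-\vp_t|\,d\mu_t\leq C
\end{equation}
whenever $N'$ is the part of $N_t(V)$ in a fixed finite union of charts.

In particular $F(T\xi)/T\to f(\xi)$ locally uniformly. We can therefore choose balls $V_0\Subset V$ about $\xi^0$ so that all subgradients of $F$ on $TV$ have norm at most $\delta$. Write $N=N_t(V)$.

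\emph{Step 2: the set $G_t$.} Balls, gradients and Laplacians refer to $\omega_t$, and $\av$ denotes an average. Since the Ricci curvature vanishes, volume doubling, the weak maximal inequality, the Poincar\'e and mean value inequalities and Gaussian heat kernel bounds hold with constants depending only on $n$ \cite{SC}.

Put $y=x/\sqrt T$. Then $|\nabla y|^2+\sqrt T|\Delta y|\leq C\tr_{\omega_t}\omega^0$ on $X_t$. Let $\hat y=e^{\tau\Delta}y$, where $\tau=T^{1/4}$. Using Bochner's formula for the second estimate,
$$\int|y-\hat y|\,d\mu_t\leq\tau\int|\Delta y|\,d\mu_t\leq\frac C\tau,\qquad\int|\nabla^2\hat y|^2d\mu_t=\int|\Delta\hat y|^2d\mu_t\leq\frac C\tau.$$
Let $\kappa>0$ be a dimensional constant, fixed in Step 3. Choose $N'$ as in \eqref{lone} with $\mu_t(N\setminus N')$ much smaller than $\kappa\ve$. The function
$$H=\tr_{\omega_t}\omega^0+1_{N'}|F(x)-\vp_t|+\tau\big(|y-\hat y|+|\nabla^2\hat y|^2\big)$$
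has bounded integral.

Fix $0<c_1<\mathrm{dist}(V_0,\partial V)$. For $q\in N_t(V_0)$, let $\rho=\min(|y-y(q)|,c_1\sqrt T)$ on $N$, and $\rho=c_1\sqrt T$ elsewhere. Put $B_r=B(q,r)$ and $W_R=\{\rho<R\}$, and let $\ell$ be an affine function supporting $F$ at $x(q)$. Define $G_t$ as the set of $q\in N'\cap N_t(V_0)$ such that, for all $r>0$ and $0<R<c_1\sqrt T$,
\begin{gather}
\av_{B_r}H\leq C,\qquad\av_{B_r}1_{N\setminus N'}\leq\kappa,\label{g1}\\
F(x)-\ell(x)\leq C\rho^2\ \text{ on }N,\qquad\mu_t(W_R)\leq CR^mT^{-m/2},\label{g2}\\
\mu_t(B_C)\geq C^{-1}T^{-m/2}.\label{g3}
\end{gather}

For $C$ large, depending on $\ve$, these conditions exclude measure at most $\ve$. For \eqref{g1} this is the maximal inequality on $X_t$. For \eqref{g2}, apply the Euclidean maximal inequality to the measure $\Delta_yF+T^{m/2}y_*(\mu_t|_N)$, which has mass $O(T^{m/2})$ on $\sqrt TV$. At a point where its maximal function is bounded, the spherical means of the nonnegative convex function $F-\ell$ grow at most quadratically. Hence so does $F-\ell$.

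For \eqref{g3}, divide each chart into boxes in which $\sqrt T\xi$ ranges over a unit cube. Each box has measure $\asymp T^{-m/2}$. Integration along straight segments bounds the mean $\omega_t$-distance between two of its points by $C\av(\tr_{\omega^0}\omega_t)^{1/2}$. Since $\int\tr_{\omega^0}\omega_t\,(\omega^0)^n$ is constant, Chebyshev's inequality gives \eqref{g3}.

\emph{Step 3: the Schwarz lemma.} Let $q=q_t\in G_t$, and define on all of $X_t$
$$\psi=\ell(x)+\delta|y-y(q)|^2.$$
Since $\theta$ is K\"ahler on $\Y$ and $\delta$ is small, $\theta+dd^c\psi\geq C^{-1}\omega^0$. This global inequality is the purpose of Lemmas \ref{interior} and \ref{model}.

The bisectional curvature of $\omega^0$ is bounded above. To see this, embed $\Y$ locally in $\C^M$, and write $y_j=\Re w'_j+h_j/\sqrt T$. Here $h_j$ is smooth on $\C^M$, and $w'_j$ is a multiple of the logarithm of a local equation of a multiple of $E_j$. Then $\omega^0$ is induced, by a holomorphic immersion, from the metric $\theta+\delta\,dd^c\sum_j(\Re w_j'+h_j/\sqrt T)^2$ on a region of $\C^M\times\C^m$ where $|\Re w'|\leq C\sqrt T$. This metric is uniformly Euclidean with bounded derivatives, and bisectional curvature decreases on submanifolds.

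The Chern--Lu inequality now shows that, for a large constant $A$,
$$u=\log(1+\tr_{\omega_t}\omega^0)+A(\psi-\vp_t)\quad\text{satisfies}\quad\Delta u\geq-C.$$
Outside $N\setminus N'$ we have $u\leq C(H+\rho^2)$. On $N'$ this holds because $\ell\leq F$, and off $N$ it holds by \eqref{linf}. The Poincar\'e inequality on dyadic balls and \eqref{g1} give $\av_{B_r}\rho^2\leq Cr^2$. So for $r\geq1$ the mean value inequality yields
$$\sup_{B_r}u_+\leq C_n\av_{B_{2r}}u_++Cr^2\leq Cr^2+C_n\kappa\sup_{B_{2r}}u_+.$$
We take $\kappa=1/(8C_n)$ and iterate, using that $u$ is bounded on each $X_t$. The result is $u\leq Cr^2$ on $B_r$. By \eqref{upper} and \eqref{g2} we also have $\vp_t-\psi\leq C(1+\rho^2)$ on $N$. Therefore
\begin{equation}\label{schwarz}
\tr_{\omega_t}\omega^0+|\vp_t-\ell(x)|\leq C(r,R)\quad\text{on }B_r\cap W_R.
\end{equation}
In a fixed chart $\omega_t^n\asymp(\omega^0)^n$, so there \eqref{schwarz} gives $\omega_t\asymp\omega^0$. In particular this holds on a ball of definite radius about $q$.

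\emph{Step 4: removing the dependence on $r$.} We have $|\nabla\hat y|^2\leq e^{\tau\Delta}|\nabla y|^2$. By \eqref{g1} and the heat kernel bound, this gives $|\nabla\hat y|\leq C$ on $B_{\sqrt\tau}$. By \eqref{schwarz}, $y-\hat y$ has bounded gradient on $B_{r+1}\cap W_{R+1}$, and by \eqref{g1} it tends to zero in mean. So it tends to zero uniformly on $B_r\cap\overline{W_R}$, and $\rho\leq Cr+o(1)$ there. Take $R=Cr+1$. Since $B_r$ is connected, for each fixed $r$ and small $t$ we get
\begin{equation}\label{inside}
B_r\subset W_{Cr+1},\qquad\sup_{B_r}|y-\hat y|\to0.
\end{equation}

Pass to a pointed measured Gromov--Hausdorff limit of $(X_t,\omega_t,q_t)$, with the measures $T^{m/2}\mu_t$. By \eqref{g2}, \eqref{g3} and \eqref{inside}, the limit measure is nonzero and gives balls of radius $r\geq1$ about the base point mass at most $Cr^m$. The Hessians of the $\hat y_j$ tend to zero in mean square. Hence the functions $\hat y_j-\hat y_j(q)$ converge to harmonic functions whose gradients have constant inner products \cite{AH}. These limits are linearly independent, because $\omega_t\asymp\omega^0$ near $q$.

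By the splitting theorem \cite{CC,Gi}, in the form of \cite[Lemma 1.21]{ABS}, the limit is a metric measure product $\R^m\times Z$, and these functions are linear coordinates on $\R^m$. The volume bound shows that $Z$ has finite measure. It is an $\mathrm{RCD}(0,2n-m)$ space, and a noncompact one has at least linear volume growth. So $Z$ is compact.

Consequently, for each $R$ there is $D$ such that $W_{R+1}$ misses $\partial B_D$ for small $t$. Take any connected finite union of charts containing $q$. Its part where $|\Re w|<R$ is connected and lies in $W_{R+1}$, so it lies in $B_D$. Thus \eqref{schwarz} holds on $\{|\Re w|<R\}$ in every chart for small $t$, with a constant that does not depend on the chart.

\emph{Step 5: the limit.} In the coordinates $(s,w)$, the metrics $\omega_t$ are Ricci-flat and locally uniformly Euclidean. By the local Calabi and Schauder estimates, a subsequence converges smoothly in every chart, and so does $\vp_t-\ell(x)$. The periods in $\Im w$ tend to zero, so the limit potential is a function $v(s,\Re w)$ on $S^\circ\times\R^m$. By Step 4 it is bounded on $S^\circ\times\{|\Re w|\leq R\}$. The limit metric is $\theta'+dd^cv$, where $\theta'$ is the limit of $\theta+dd^c\ell(x)$, a K\"ahler form on $S$ in an ample real class. Its volume form is a constant multiple of $|\Omega_E\wedge dw|^2$.

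Since $y-\hat y\to0$ and $\nabla^2\hat y\to0$ in mean, the forms $dw_j$ are parallel in the limit. Their Gram matrix is therefore constant. By the block determinant formula, the metric on each slice $S^\circ\times\{w\}$ has volume form a constant multiple of $|\Omega_E|^2$. Its potential is bounded, so it solves this Monge--Amp\`ere equation on all of $S$. By uniqueness \cite{EGZ}, it is the Ricci-flat metric $\omega_S$ in $[\theta']$, which is an orbifold metric \cite{KT}. Hence $v=v_1(s)+v_2(\Re w)$. The constancy of the Gram matrix then says that $v_2$ has constant Hessian.
\end{proof}

\section{Proofs of the main results}
We first find special Lagrangians in $S$. For $d=2$, the surface $S$ is abelian or is a K3 surface with Du Val singularities. Both $S$ and $\omega_S$ depend on the points $q_t$, so the classes must be chosen independently of them.

\begin{lemma}\label{k3}
Let $d=2$. There is a set $\mathcal{C}\subset\Lambda$ with the properties stated before Theorem \ref{tower}, such that the following holds for all $S$, $\omega_S$ and $s_\infty$ as above. Every $\gamma\in\mathcal{C}$ is represented by a compact connected special Lagrangian surface $\Sigma\subset S^\circ$ through $s_\infty$, of genus $1+\gamma^2/2$.
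\end{lemma}
\begin{proof}
Nonzero classes in $\Lambda_\Q$ have nonzero periods. Let $\gamma'\in\Lambda$ have positive square, and multiply $\Omega_E$ by a phase so that the period of $\gamma'$ is positive. The phases that occur are dense, since $\Lambda_\R$ contains the positive plane spanned by $\Re\Omega_E$ and $\Im\Omega_E$.

The space $\Lambda'=\{\beta\in\Lambda_\Q:\beta\cdot\Im\Omega_E=0\}$ is nondegenerate, with exactly one positive direction. Let $h$ be the orthogonal projection of $\Re\Omega_E$ to $\Lambda'_\R$. Then $h^2>0$, and $h\cdot\beta\neq0$ for all nonzero $\beta\in\Lambda'$. Let $\Lambda^\vee$ be the dual lattice. The hyperplanes $\beta^\perp$ with $0\neq\beta\in\Lambda^\vee\cap\Lambda'$ and $\beta^2\geq-2$ are locally finite in the positive cone. So we can choose $\gamma_0\in\Lambda\cap\Lambda'$ near the ray of $h$, with $\gamma_0^2>0$ and
\begin{equation}\label{chamber}
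\gamma_0\cdot\beta>0\quad\text{whenever}\quad\beta\in\Lambda^\vee\cap\Lambda',\quad\beta^2\geq-2,\quad h\cdot\beta>0.
\end{equation}
Let $\mathcal C$ consist of the classes $k\gamma_0$, $k\geq3$, as $\gamma'$ varies.

Rescale $\Omega_E$ by a positive constant, and let $S'$ be the hyperk\"ahler rotation of $S$ with K\"ahler form $\Re\Omega_E$. Its minimal resolution $\tilde S'$ is a torus or a K3 surface. Classes in $\Lambda$ come from $H^2_c(S^{\rm reg},\Z)$, so they are integral on $\tilde S'$. The class $\gamma_0$ is orthogonal to $\omega_S$ and $\Im\Omega_E$, so it has type $(1,1)$. It has degree zero on the exceptional curves.

Write the class of any other irreducible curve of $\tilde S'$ as $\beta+\beta'$, with $\beta\in\Lambda^\vee$ and $\beta'\perp\Lambda$. Both $\Im\Omega_E$ and $\omega_S$ vanish on the curve. Hence $\beta\in\Lambda'$, and $\beta'^2\leq0$ by the Hodge index theorem, so $\beta^2\geq-2$. Also $h\cdot\beta>0$, since this is the area of the curve. By \eqref{chamber}, $\gamma_0$ is ample on $S'$.

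For $k\geq3$ the class $k\gamma_0$ is then very ample, by the theorems of Lefschetz and Saint-Donat \cite{SD}. A general member through $s_\infty$ is smooth and connected, and avoids the finite set $S\setminus S^\circ$. It is special Lagrangian in $S$, and adjunction gives its genus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
Take any sequence $t\to0$, and a subsequence along which $\vp_t$ has a profile at every deepest stratum. By Lemmas \ref{interior} and \ref{model}, finitely many of the sets $G_t$ of Proposition \ref{product} carry all but an arbitrarily small part of $\mu_t$. If either assertion of the theorem failed, we could therefore find points $q_t$ at which it fails, all in one such family of sets $G_t$. So it is enough to prove both assertions at the points of a sequence $q_t$ as in Proposition \ref{product}.

Let $\Sigma\subset S^\circ$ be a special Lagrangian through $s_\infty$ in the class $\gamma$. It is a point if $d=0$, a simple closed geodesic if $d=1$, and is given by Lemma \ref{k3} if $d=2$. Every $\Q$-Cartier divisor on $\Y$ has zero first Chern class on $\Sigma$; for $d=2$ this holds because $\gamma$ is transcendental. In particular the bundles $\mathcal O(E_j)$ have smooth unitary trivializations near $\Sigma$. In these trivializations the sections $\tau_j$ become functions $\zeta_j$ with $|\zeta_j|^2=e^{-x_j}$.

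Let $O$ be a tubular neighborhood of $\Sigma$ in $S^\circ$, and let $r$ be a smooth retraction onto $O$ of a neighborhood in $\Y$. Consider the map
$$\Big(r,\ \frac{-2\log\zeta_1-x_1(q_t)}{\sqrt T},\ \dots,\ \frac{-2\log\zeta_m-x_m(q_t)}{\sqrt T}\Big).$$
In each chart it differs from $(s,w)$ by $O(T^{-1/2})$, with all derivatives. It therefore identifies an open subset of $X_t$ with
$$\big(O\times\{|\Re w|<1\}\big)/\Gamma_t,\qquad\Gamma_t=4\pi\sqrt{-1}\,T^{-1/2}\Z^m.$$
After a translation in $\Im w$ and a small diffeomorphism of $O$, the point $q_t$ corresponds to $o=(s_\infty,0)$. On the cover, $\omega_t$ converges smoothly to $\omega_S+dd^cQ$, and $T^{-m/2}\Omega_t$ converges to a constant multiple of $\Omega_E\wedge dw$. By periodicity the convergence is uniform in $\Im w$. The submanifold $\tilde M=\Sigma\times\sqrt{-1}\,\R^m$ is special Lagrangian for the limit.

We perturb $M_t=\tilde M/\Gamma_t$ by McLean's method \cite{Mc}, working on the cover as Zhang does for tori in \cite{Zh}. The form $\omega_t$ is exact on $M_t$. Indeed it is cohomologous to $\theta$, and in $\Y$ the inclusion of $M_t$ is homotopic to its projection to $\Sigma$. Multiply $T^{-m/2}\Omega_t$ by a phase to obtain a form $\Omega_t'$ with positive integral over $M_t$. These phases converge.

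For a small $\Gamma_t$-periodic $1$-form $a$ on $\tilde M$, let $\iota_a$ be the exponential of the corresponding normal field, taken in the limit structure. Put
$$\mathcal P_t(a)=(\iota_a^*\omega_t,\ \iota_a^*\Im\Omega'_t).$$
This maps periodic $C^{1,\alpha}$ forms to pairs of $C^{0,\alpha}$ forms that are exact on $M_t$, with norms taken on $\tilde M$. On a fixed ball, $\mathcal P_t$ has uniformly bounded second derivative, and differs by $o(1)$ in $C^1$ from the map $\mathcal P_\infty$ of the limit structure. We have $\mathcal P_\infty(0)=0$, and up to nonzero constants its linearization is $a\mapsto(da,d{*a})$.

This operator has a right inverse $R_t$ bounded independently of $t$. To see this, take the solution orthogonal to the harmonic forms on $M_t$. The first positive eigenvalue of the Hodge Laplacian on $M_t$ is bounded below, because $M_t$ is the product of $\Sigma$ with a shrinking flat torus. This bounds the mean square of the solution, hence its $L^2$ norm on unit balls of $\tilde M$. Schauder estimates on $\tilde M$ then bound its $C^{1,\alpha}$ norm.

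The space $\mathcal H$ of harmonic $1$-forms on $M_t$ is independent of $t$, and evaluation $\mathcal H\to T_o^*\tilde M$ is onto. For $d=2$ this holds because the canonical system of $\Sigma$ has no base points. Subtracting elements of $\mathcal H$, we may arrange that the forms in the image of $R_t$ vanish at $o$.

The contraction principle now gives $a_t$ in the image of $R_t$ with $\mathcal P_t(a_t)=0$ and $\|a_t\|_{C^{1,\alpha}}\to0$. Then $M=\iota_{a_t}(M_t)$ is a compact special Lagrangian through $q_t$, diffeomorphic to $(S^1)^m\times\Sigma$. It is embedded because it is a normal graph, and smooth by elliptic regularity. We have $\int_M\Omega_t\to\pm(2\pi\sqrt{-1})^m\int_\gamma\Omega_E$. Since $M$ is calibrated, \eqref{mass} gives \eqref{volume}.

If $d\leq1$, then $\mathcal H$ is the $n$-dimensional space of constant forms, and $\mathcal P_\infty(h)=0$ for all small $h\in\mathcal H$. The same argument, with $h$ as a parameter, gives solutions $a_t(h)=h+o(1)$, where the error and its $h$-derivative tend to zero in $C^{1,\alpha}$. The resulting map from $\{|h|<c'\}\times\tilde M$ is $\Gamma_t$-equivariant and $C^1$-close to a linear isomorphism. So these tori fiber a neighborhood of $M$.

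Finally, consider any compact special Lagrangian through $q_t$, and lift it to the cover. By the monotonicity formula, the lift has volume at least $C^{-1}$ in a ball of fixed radius about $o$. This ball covers its image at most $CT^{m/2}$ times. So the special Lagrangian has volume at least $C^{-1}T^{-m/2}$, which is the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
$(a)\Rightarrow(b)$: here $m\geq1$, so $d=3-m\leq2$, and we apply Theorem \ref{tower} with any $\gamma\in\mathcal C$.

$(b)\Rightarrow(c)$ is immediate.

$(c)\Rightarrow(a)$: suppose that the distance is finite. By \cite{To,Ta}, after a base change the polarized family has a central fiber with canonical singularities. By \cite[Theorem 1.4]{RZ}, the metrics converge smoothly on its regular part, which carries the full volume. So, outside a set of arbitrarily small measure, every point of $X_t$ is the center of a ball of definite radius and bounded geometry. The monotonicity formula bounds from below the volume of any compact minimal submanifold through such a point, and this contradicts $(c)$.
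\end{proof}

\end{document}
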